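# Classicality and companion points on unitary eigenvarieties without Taylor–Wiles hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x$ be a point of the eigenvariety of a definite unitary group in $n$ variables, split at $p$. Suppose its Galois representation is absolutely irreducible and de Rham, with distinct Hodge–Tate weights and multiplicity-free Weil–Deligne representations at $p$. We prove that this representation comes from a classical automorphic form. There is no hypothesis on the prime $p$, the slope, the tame level or the residual representation. We also determine all companion points, and prove that partial classicality is equivalent to being partially de Rham. The proofs use no patching.

## 1. Introduction

When is an overconvergent eigenform classical? Coleman [Col] proved that small slope suffices. This was extended to Hilbert modular forms by Sasaki, Tian [Ti], Pilloni–Stroh and Tian–Xiao, and to many PEL Shimura varieties in [BPS]. The Fontaine–Mazur conjecture predicts a criterion valid for every slope: the Galois representation should be de Rham. We prove this criterion in arbitrary rank, assuming irreducibility and a regularity condition on Frobenius.

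### 1.1. Setting

Let $p$ be any prime and $F/F^+$ a CM extension in which all places $v\mid p$ of $F^+$ split. Let $G$ be the unitary group of a totally definite Hermitian space of dimension $n\ge2$. Choose a place of $F$ above each $v\mid p$, with completion $K_v$, so that $G(F^+\otimes\mathbf Q_p)=\prod_v\mathrm{GL}_n(K_v)$.

Let $B=TN$ be the upper triangular Borel subgroup, $T_0$ and $N_0$ the integral points, and $T^+=\{z\in T: zN_0z^{-1}\subset N_0\}$. Let $E/\mathbf Q_p$ be a large finite extension, which we enlarge freely. Put $\Sigma_v=\mathrm{Hom}(K_v,E)$ and $\Sigma=\coprod_v\Sigma_v$. The $E$-linear Lie algebras are $\mathfrak g=\prod_{\tau\in\Sigma}\mathfrak{gl}_n\supset\mathfrak b\supset\mathfrak t$.

Fix any tame level $U^p$ and put
$$\Pi=C^0\big(G(F^+)\backslash G(\mathbf A_{F^+}^\infty)/U^p,\,E\big).$$
Let $\mathbb T$ be the $E$-algebra of spherical Hecke operators at the split places outside a finite bad set. The monoid $T^+$ acts on $(\Pi^{\rm la})^{N_0}$ by $U_z=\sum_{u\in N_0/zN_0z^{-1}}uz$.

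The points of the eigenvariety $\mathcal E$ are the systems of eigenvalues $x=(\theta,\delta)$ occurring in this space, where $\theta$ is a character of $\mathbb T$ and $\delta=(\delta_{v,i})$ is a character of $T$. Attached to $\theta$ is a semisimple $n$-dimensional representation $\rho_x$ of $\mathrm{Gal}(\bar F/F)$, with restrictions $\rho_{x,v}$ to $K_v$. We use the normalizations of [BHS3], so the cyclotomic character $\varepsilon$ has weight $1$. Put
$$\tilde\delta_{v,i}=\delta_{v,i}\,\varepsilon^{1-i},\qquad \kappa_{\tau,i}(x)=\mathrm{wt}_\tau(\tilde\delta_{v,i})\quad(\tau\in\Sigma_v).$$
The $\kappa_{\tau,i}(x)$ are the $\tau$-Sen weights of $\rho_{x,v}$. We use the following terms.

* $x$ is **integral** if $\kappa(x)\in(\mathbf Z^n)^\Sigma$. For $k\in(\mathbf Z^n)^\Sigma$, let $[k]$ be the algebraic character of $T$ with exponents $k_{\tau,i}+i-1$. For integral $x$ we write $\delta=\chi[\kappa(x)]$ with $\chi$ smooth, and put $x_k=(\theta,\chi[k])$. The $x_k$ lying in $\mathcal E$ are the **companion points** of $x$.
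* $x$ is **regular at $v$** if $\tilde\delta_{v,i}/\tilde\delta_{v,j}$ is not algebraic for $i\neq j$. For de Rham $\rho_{x,v}$, this says that the semisimplified Weil–Deligne representation is multiplicity free. For crystalline $\rho_{x,v}$, it says that the linearized Frobenius has distinct eigenvalues.
* For $J\subset\Sigma$, an integral point is **$J$-classical** if it has an eigenvector generating a finite-dimensional representation of $\prod_{\tau\in J}\mathfrak{gl}_n$. It is **classical** if this holds for $J=\Sigma$. The eigenvector is then locally algebraic, so $\theta$ comes from an automorphic representation of $G$ of tame level $U^p$ [Em2, §3.2].
* For $\tau\in\Sigma_v$, $\rho_x$ is **$\tau$-de Rham** if the $\tau$-component of $D_{\rm dR}(\rho_{x,v})$ has dimension $n$.

If $x$ is regular at $v$, then $D_{\rm rig}(\rho_{x,v})$ has a unique triangulation whose $i$-th parameter is $\tilde\delta_{v,i}$ times an algebraic character (see (A5) and (A6) below). Let $k^0_{\tau,i}$ be the $\tau$-weight of that parameter.

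Write $k'\uparrow k$ if $k'$ is obtained from $k$ by a possibly empty sequence of swaps, each exchanging two entries $k_{\tau,i}>k_{\tau,j}$ with $i<j$.

### 1.2. Results

Let $x\in\mathcal E$, and assume that $\rho_x$ is absolutely irreducible.

**Theorem A (classicality).** *Suppose that for all $v\mid p$ the point $x$ is regular at $v$, and $\rho_{x,v}$ is de Rham with distinct Hodge–Tate weights at each embedding. Let $k^+$ be these weights in decreasing order. Then $x_{k^+}$ is a classical point of $\mathcal E$. In particular $\rho_x$ is automorphic, and $x$ itself is classical if its weight is dominant.*

**Theorem B (companion points).** *Suppose that $x$ is integral and regular at all $v\mid p$. Then $x_k\in\mathcal E$ if and only if $k^0\uparrow k$.*

In Theorem B, $\rho_x$ need not be de Rham and the weights need not be distinct.

**Theorem C (partial classicality).** *Let $x$ be integral and $J\subset\Sigma$. Suppose that $x$ is regular at the places underlying $J$, and that $\kappa_\tau(x)$ has distinct entries for each $\tau\in J$. Let $k^J$ be obtained from $\kappa(x)$ by putting these entries in decreasing order. Then $x_{k^J}$ is a $J$-classical point of $\mathcal E$ if and only if $\rho_x$ is $\tau$-de Rham for all $\tau\in J$.*

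Theorem A follows from the case $J=\Sigma$ of Theorem C.

### 1.3. Previous results

In rank two, the de Rham criterion goes back to Kisin [Ki], with later work of Emerton and Pan [Pan]. Jiang [J1, J2] recently proved it for Hilbert modular forms of all regular weights, without a finite slope or Frobenius regularity assumption. The main content of Theorem A is therefore in rank $n\geq3$.

In arbitrary rank, Chenevier [Ch3] treated non-critical points. The conjecture for crystalline points is formulated by Breuil, Hellmann and Schraen in [BHS2] and [BHS3, Conj. 5.1.1]. The description of companion points was conjectured by Breuil [Br] and Hansen [Ha].

In [BHS3, Thms. 1.1 and 1.3], classicality and the existence of companion points are proved for crystalline points with distinct weights and with Frobenius eigenvalue ratios different from $1$ and $q_v$. That proof assumes the Taylor–Wiles hypotheses:

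* $p>2$;
* $F/F^+$ is unramified and $G$ is quasi-split at all finite places;
* $U^p$ is hyperspecial at inert places;
* the residual representation has adequate image over $F(\zeta_p)$.

The extensions in [BD], [Wu1], [Wu2] and [He] also rest on Taylor–Wiles patching.

Theorems A and B remove all these hypotheses. For example, $p$ may be $2$ and the residual representation may be trivial. Monodromy and the eigenvalue ratio $q_v$ are also allowed.

The "only if" direction of Theorem C is essentially due to Ding and Wu [Wu1]. The "if" direction was predicted in rank two by Ding [Di, Rem. 3.3], and Hsu [Hs] asks the analogous question for Hilbert modular forms.

We do not treat reducible $\rho_x$ or repeated Frobenius eigenvalues, and we do not prove Breuil's full socle conjecture. Theorem A cannot be strengthened to say that every eigenvector at $x_{k^+}$ is classical: this fails for $n=3$ [HHS].

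### 1.4. The idea

Take $n=2$. Let $M$ be the dual of the space of forms near a point of dominant weight. It is free over $E[[s]]$, where $s$ is a weight variable.

Linear algebra on the Galois side gives a factorization $s=cd$. Here $c$ measures whether the triangulation is critical, and $d$ is an entry of the Fontaine operator. If the point is not classical, then $M/sM$ is a quotient of the module of companion forms, on which $c=0$. Hence $cM\subset sM=cdM$, and so $M=dM$. At a de Rham point $d$ is not a unit, which contradicts Nakayama's lemma.

In higher rank we first descend to the companion point $x_{k^0}$ (§6). We then apply this argument along $\mathrm{GL}_1\subset\mathrm{GL}_2\subset\dots\subset\mathrm{GL}_n$ (§7). The functor in §3 is an unpatched version of those in [BHS3, HHS]. The use of two flags stable under the Fontaine operator comes from [BHS3].

## 2. Standard inputs

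**(A1)** [Em1, Em2] Let $V\subset\Pi^{\rm la}$ be closed and stable under $B$ and $\mathbb T$. Its Jacquet module is dual to a coherent sheaf $\mathcal M_V$ on the character space $\widehat T$, which is a quotient of $\mathcal M=\mathcal M_{\Pi^{\rm la}}$. For an ideal $\mathcal I$ of finite colength, $\mathcal M_V/\mathcal I\mathcal M_V$ is dual to $\mathrm{Hom}_{T^+}(\mathcal O_{\widehat T}/\mathcal I,V^{N_0})$. The space $\mathcal E$ is the relative spectrum of the $\mathcal O_{\widehat T}$-algebra generated by $\mathbb T$ in $\mathcal End(\mathcal M)$.

**(A2)** [Ch1, Ch2, Lo; see also BHS1, §3] The space $\mathcal E$ is reduced. Each $x$ has a basis of *standard* neighbourhoods $\mathrm{Sp}\,A$. This means that $\mathrm{Sp}\,A$ is finite via $\kappa$ over a polydisc $\Omega$ centred at $\kappa(x)$, that $x$ is its only point above $\kappa(x)$, and that $\mathcal M(\mathrm{Sp}\,A)$ is finite free over $\mathcal O(\Omega)$.

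**(A3)** [Ch1, Lo] Let $z_0=(\mathrm{diag}(p^{n-1},\dots,p,1))_v$ and $a\in E^\times$. On each $T_0$-eigenspace of $(\Pi^{\rm la})^{N_0}$, the generalized kernel of $U_{z_0}-a$ is finite-dimensional, and $U_{z_0}-a$ is bijective on the quotient by it.

**(A4)** [CH, Gu, BC] The $\rho_y$ are interpolated by a pseudocharacter on $\mathcal E$. If $\rho_x$ is absolutely irreducible, then on a small neighbourhood $\mathrm{Sp}\,A$ it is the trace of a representation $\rho_A$ with absolutely irreducible fibres. The algebra $\mathbb T$ acts semisimply on locally algebraic vectors, and $\rho_y$ is de Rham at classical points $y$.

**(A5)** [KPX, 6.3.10 and 6.3.13] At every $y\in\mathcal E$, the module $D_{\rm rig}(\rho_{y,v})$ has a triangulation whose parameters are the $\tilde\delta_{y,v,i}$ up to algebraic characters. On a Zariski open dense subset they can be taken to be exactly the $\tilde\delta_{y,v,i}$.

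**(A6)** [KPX, §§4.4, 6.2; Liu] Over an affinoid algebra $A$, the cohomology of a $(\varphi,\Gamma)$-module over the Robba ring $\mathcal R_A$ is a perfect complex in degrees $[0,2]$, compatible with base change.

Over $E$, the modules $\mathcal R_E(\eta)[1/t]$ are simple with endomorphism ring $E$. Two of them are isomorphic exactly when their characters differ by an algebraic character.

A torsion $(\varphi,\Gamma)$-module $S$ has $\dim H^0(S)=\dim H^1(S)<\infty$, and $H^0(S)$ is the space of $\Gamma$-invariants in its localization at $\zeta_{p^m}-1$ for $m\gg0$. Considering the eigenvalues of $\mathrm{Lie}\,\Gamma$, it follows that $\mathrm{Hom}(t^r\mathcal R_E(\eta),S)=0$ for $r\gg0$.

**(A7)** [Hu] Let $\Delta(k)$ be the Verma module of highest weight $[k]$, and $L(k)$ its simple quotient. If $k'\uparrow k$, then $\Delta(k')\subset\Delta(k)$. The constituents of $\Delta(k)$ are the $L(k')$ with $k'\uparrow k$. If each $k_\tau$ has distinct entries, and $k'\uparrow k$ is obtained by swapping two entries adjacent in value, then $L(k')$ has multiplicity one in $\Delta(k)$.

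## 3. An exact functor

Let $\mathcal C$ be the category of finitely generated, locally $\mathfrak b$-finite $U(\mathfrak g)$-modules with integral generalized weights. Its objects have finite length. Let $N$ act on $X\in\mathcal C$ by exponentiation, and let $T$ act on each generalized weight space by the corresponding algebraic character.

Then $B$ acts on $\mathrm{Hom}_{\mathfrak g}(X,\Pi^{\rm la})$ by conjugation. The group $N$ acts smoothly and $\mathfrak t$ acts nilpotently, so $T_0$ acts locally finitely. The operators $U_z$ act on the $N_0$-invariants.

For an integral point $x$, with associated pair $(\theta,\chi)$, let $\Phi_x(X)$ be the dual of the generalized $(\theta,\chi)$-eigenspace of $\mathbb T[T^+]$ in $\mathrm{Hom}_{\mathfrak g}(X,\Pi^{\rm la})^{N_0}$. This covariant functor is the same for all companions of $x$.

By construction, $\Phi_x(\Delta(k))\ne0$ if and only if $x_k\in\mathcal E$. If $k_\tau$ is strictly decreasing for $\tau\in J$, then
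$$x_k\text{ is }J\text{-classical}\iff\Phi_x\Big(\bigotimes_{\tau\in J}L(k_\tau)\otimes\bigotimes_{\tau\notin J}\Delta(k_\tau)\Big)\neq0.\tag{1}$$

**Proposition 3.1.** *The functor $\Phi_x$ is exact and has finite-dimensional values.*

*Proof.* We first show that $\mathrm{Hom}_{\mathfrak g}(-,\Pi^{\rm la})$ is exact. For a small compact open subgroup $H$ we have $\Pi^{\rm la}|_H\cong C^{\rm la}(H,E)^r$. Sheaves on a profinite set have no higher cohomology, so we may replace $C^{\rm la}(H,E)$ by the space of analytic germs at $1$.

Fix a Lie lattice $\mathfrak g_0\subset\mathfrak g$ and put $U_m=U(p^m\mathfrak g_0)$. By Taylor expansion, the germs are the linear forms on $U(\mathfrak g)$ that are bounded on some $U_m$. A $\mathfrak g$-map from $X$ to the germs is thus a linear form on $X$ that is bounded on a finitely generated $U_m$-lattice, for some $m$. Since $U_m$ is noetherian, such a lattice meets a submodule of $X$ in a finitely generated lattice. Exactness now follows from Hahn–Banach.

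Taking $N_0$-invariants and then the generalized $\chi|_{T_0}$-eigenspace is exact. Call the result $V(X)$, and put $u=U_{z_0}-\chi(z_0)$. Let $h^0(X)$ and $h^1(X)$ be the kernel and cokernel of $V(X)\to V(X)[1/u]$. A short exact sequence in $\mathcal C$ gives a six-term exact sequence of these spaces.

By (A3), $h^0$ and $h^1$ are finite-dimensional for Verma modules. By induction on $\uparrow$, the same holds for simple modules, and hence for all $X$. But $u$ is surjective and locally nilpotent on $h^1(X)$, so $h^1(X)=0$. Thus $h^0$ is exact and finite-dimensional, and $\Phi_x$ is the dual of a functorial direct summand of it. ∎

Let $Y$ be an affine subspace of the space of weights $\kappa$, with coordinate ring $\mathcal O(Y)$. The universal Verma module $\Delta_Y=U(\mathfrak g)\otimes_{U(\mathfrak b)}\mathcal O(Y)$ has fibres $\Delta(\kappa)$. A **family over $Y$** is a quotient $\mathbf X$ of the bimodule $\Delta_Y$ that is flat over $\mathcal O(Y)$.

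Such a quotient has the form $U(\mathfrak g)/\mathfrak a$, where the left ideal $\mathfrak a$ contains $\mathrm{Lie}\,N$ and is $T$-stable. Thus $\mathfrak a$ is $B$-stable. Applying (A1) to $\Pi^{\rm la}[\mathfrak a]$ gives a coherent quotient $\mathcal M_{\mathbf X}$ of $\mathcal M$, living over $Y$.

**Lemma 3.2.** *Let $y$ be integral with $k=\kappa(y)\in Y$. The completed stalk $\widehat{\mathcal M}_{\mathbf X,y}$ is finite free over $\widehat{\mathcal O}_{Y,k}$. Its fibre at $k$ is $\Phi_y(\mathbf X_k)$, with the $T^+$-action twisted by $[k]$.*

*Proof.* Let $\mathfrak m_k\subset\mathcal O(Y)$ be the ideal of $k$. Evaluation at $1$ and (A1) identify $\widehat{\mathcal M}_{\mathbf X,y}/\mathfrak m_k^r$ with $\Phi_y(\mathbf X/\mathbf X\mathfrak m_k^r)$, up to this twist. By right exactness,
$$\widehat{\mathcal M}_{\mathbf X,y}\otimes Q=\Phi_y(\mathbf X\otimes Q)$$
for every finite length $\widehat{\mathcal O}_{Y,k}$-module $Q$. The right side is exact in $Q$, which gives freeness. ∎

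**Lemma 3.3.** *For each affinoid $\mathrm{Sp}\,A\subset\mathcal E$ there is a constant $C_A$ with the following property. If $y\in\mathrm{Sp}\,A$ is integral, and $\kappa(y)-k'$ is a sum of more than $C_A$ simple roots, then $\Phi_y(\Delta(k'))=0$.*

*Proof.* Let $C_A$ bound $v_p(\delta_y(z_0))$ on $\mathrm{Sp}\,A$. Each simple root takes the value $p$ on $z_0$. So $y_{k'}$ would have a $U_{z_0}$-eigenvalue of negative valuation. This is impossible, since $U_{z_0}$ has norm at most $1$. ∎

## 4. The Fontaine operator and two flags

From now on $x$ is integral, $\rho_x$ is absolutely irreducible, and $\Phi=\Phi_x$. For $x_k\in\mathcal E$ put
$$A_k=\widehat{\mathcal O}_{\mathcal E,x_k},\qquad M_k=\widehat{\mathcal M}_{x_k},\qquad s_{\sigma,l}=\kappa_{\sigma,l}-k_{\sigma,l},\qquad\Lambda=E[[s_{\sigma,l}]].$$
By (A2), $M_k$ is finite free over $\Lambda$, and $A_k\subset\mathrm{End}_\Lambda(M_k)$ is reduced. Hence $A_k$ embeds in $A_k\otimes_\Lambda\mathrm{Frac}\,\Lambda$, which is a product of fields. We call these the *generic points*.

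We compare different companions as follows. Let $Z\neq0$ be a $\mathbb T[T^+]$-subquotient of $\Phi(\Delta(k))$, and let $C_Z$ be the image of $\mathbb T[T^+]$ in $\mathrm{End}(Z)$. Since $\mathbb T[T^+]$ has dense image in $A_k$, the ring $C_Z$ is a quotient of $A_k$. It therefore carries a deformation $\rho_Z$ of $\rho_x$.

By Chebotarev's theorem, the trace of $\rho_Z$ is determined by the action of $\mathbb T$. Since $\rho_x$ is absolutely irreducible, the trace determines $\rho_Z$ (Carayol). Thus **$\rho_Z$ does not depend on $k$**, and it is compatible with passing to subquotients of $Z$.

Fix $\tau\in\Sigma_v$, and abbreviate $k_l=k_{\tau,l}$, $\kappa_l=\kappa_{\tau,l}$ and $s_l=s_{\tau,l}$. Extend $\tau$ to $K_v(\mu_{p^\infty})$. For a $(\varphi,\Gamma)$-module $D$ over $\mathcal R_A$, let $\mathcal D^+(D)$ be the $\tau$-component of $D^{+}_{{\rm dif},m}(D)$. Here $m\gg0$, and $E$ contains $\tau(K_v(\mu_{p^m}))$.

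This is a finite projective $A[[t]]$-module with an $A$-linear operator $\nabla$ satisfying $\nabla t=t(\nabla+1)$. The functor $\mathcal D^+$ is exact, commutes with base change, and is unchanged on increasing $m$. Modulo $t$, the operator $\nabla$ is the Sen operator. For $D=D_{\rm rig}(\rho_{A,v})$, the Sen polynomial is $\prod_l(X-\kappa_l)$, by (A5) and reducedness.

Suppose the coefficient ring is local Artinian and the residual Sen weights are integers. Define
$$\mathcal V=\bigcup_r\ker\big(\nabla^r\mid\mathcal D^+[1/t]\big),\qquad\nu=\nabla|_{\mathcal V},\qquad H_a=\mathcal V\cap t^{-a}\mathcal D^+ .$$
The decomposition into generalized $\nabla$-eigenspaces reads $\mathcal D^+=\prod_{a\in\mathbf Z}t^aH_a$. Also $H_a/H_{a-1}$ is the generalized $a$-eigenspace of the Sen operator, which acts there as $a+\nu$. So $\mathcal V$ and $H_a$ are exact functors that commute with base change.

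Passing to the limit over the Artinian quotients of $A_k$, we obtain:

* a free $A_k$-module $\mathcal V$ of rank $n$ with an endomorphism $\nu$;
* an increasing filtration of $\mathcal V$ by $\nu$-stable direct summands $H_a$, such that $\nu|H_a$ has characteristic polynomial $\prod_{k_l\le a}(X-s_l)$.

By Fontaine's criterion [Fo], $\rho_x$ is $\tau$-de Rham if and only if $\nu$ vanishes modulo the maximal ideal of $A_k$.

The next lemma is a variant of results in [KPX] and [BHS3]. We include a proof because we assume only regularity.

**Lemma 4.1.** *Suppose $x$ is regular at $v$. Then $\mathcal V$ has a full flag of $\nu$-stable direct summands $\mathcal F_l$ with the following properties.*

1. *$\nu$ acts on $\mathcal F_l/\mathcal F_{l-1}$ by $s_l$.*
2. *Over an Artinian quotient $C$ of $A_k$, the flag depends only on $\rho_C$ and $\chi$.*
3. *In the fibre at the closed point, $H_a\cap\mathcal F_l\not\subset\mathcal F_{l-1}$ if and only if $a\ge k^0_l$.*

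*Proof.* Let $D=D_{\rm rig}(\rho_{A,v})$ on a standard neighbourhood $\mathrm{Sp}\,A$ of $x_k$, which we shrink as needed. We may assume $x=x_k$. Let $\mathcal Z$ be the set of points $y$ at which $D_y$ has a triangulation $\mathrm{Fil}_\bullet$ with parameters exactly $\tilde\delta_{y,l}$, and no difference $\kappa_i(y)-\kappa_j(y)$ with $i\neq j$ is an integer. By (A2) and (A5), $\mathcal Z$ is Zariski dense in every standard neighbourhood.

We construct $(\varphi,\Gamma)$-modules $0=D_0\subset D_1\subset\dots\subset D_n$ with $D_l/D_{l-1}\cong t^{r_l}\mathcal R_A(\tilde\delta_l)$, together with compatible maps $D_l\to D$ that are injective at $x$.

Suppose $D_i\to D$ has been constructed. Injectivity at a point is detected by a nonzero coefficient of a minor of $\mathcal D^+(D_i)\to\mathcal D^+(D)$. So we may assume that the map is injective at every $y$. Put $Q_y=D_y/D_{i,y}$.

Choose $r$ so large that $\mathcal R_E(\eta_x)$ has no nonzero map to the torsion submodule of $Q_x$, where $\mathcal R_A(\eta)=t^r\mathcal R_A(\tilde\delta_{i+1})$. By regularity, $D_x[1/t]$ is multiplicity free. Hence
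$$\dim H^0(Q_x(\eta_x^{-1}))\le\dim\mathrm{Hom}(\mathcal R_E(\eta_x),Q_x[1/t])\le1 .$$

For $y\in\mathcal Z$, (A6) shows that $D_{i,y}\subset\mathrm{Fil}_i$, with torsion quotient $S$. Since $H^0$ and $H^1$ of $S(\eta_y^{-1})$ have the same dimension, the long exact sequence gives
$$\dim H^0(Q_y(\eta_y^{-1}))\ge\dim H^0\big((D_y/\mathrm{Fil}_i)(\eta_y^{-1})\big)\ge1 .$$

The cone of $R\Gamma(D_i(\eta^{-1}))\to R\Gamma(D(\eta^{-1}))$ is perfect, with fibres $R\Gamma(Q_y(\eta_y^{-1}))$. Near $x$, represent it by a complex $C^\bullet$ of finite free modules whose differentials vanish at $x$. Then $C^j=0$ for $j<0$, and $C^0$ has rank at most one. The inequality on $\mathcal Z$ shows that $C^0$ has rank one and that $C^0\to C^1$ vanishes on $\mathcal Z$. As $A$ is reduced, this differential is zero.

A generator of $C^0$ is thus a class in $H^0$ of the cone. It defines an extension $D_{i+1}$ of $\mathcal R_A(\eta)$ by $D_i$, and a map $D_{i+1}\to D$ extending the given one. The induced map $\mathcal R_E(\eta_x)\to Q_x$ is nonzero. Its image is not torsion, by the choice of $r$, so it is injective. This completes the induction.

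Over an Artinian quotient $C$, the map $D_{n,C}[1/t]\to D_C[1/t]$ is an isomorphism. Put $\mathcal F_l=\mathcal V(D_{l,C})$ and pass to the limit. Property 1 is clear.

The module $D_{l,C}[1/t]$ is the largest submodule of $D_C[1/t]$ whose simple constituents are among the $\mathcal R_E(\tilde\delta_{x,j})[1/t]$ with $j\le l$. This gives property 2. Property 3 follows by applying the exact functor $H_a$ to the triangulation that defines $k^0$. ∎

At each generic point, $\nu$ has the distinct eigenvalues $s_1,\dots,s_n$. There $\mathcal F_m$ is the sum of the eigenlines with $l\le m$, and $H_a$ is the sum of those with $k_l\le a$.

## 5. The Fontaine operator on partially classical families

Let $x_k\in\mathcal E$, and let $w_{ij}$ swap the entries $(\tau,i)$ and $(\tau,j)$ of a weight. For $I\subset\{1,\dots,n\}$, let $Y_I$ be the affine subspace on which the functions $s_l=\kappa_l-k_l$, for $l\in I$, are all equal. We use two families $\mathbf X_I$ over $Y_I$.

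**(a)** Let $I$ be an interval on which $k_l$ is strictly decreasing. Then $\mathbf X_I$ is the family of parabolic Verma modules for the Levi subalgebra with the single block $\mathfrak{gl}_I$ at $\tau$. It is free over $\mathcal O(Y_I)$ by the Poincaré–Birkhoff–Witt theorem.

**(b)** Let $I=\{i,j\}$, with $i<j$ and $h=k_i-k_j>0$. Shapovalov's element [Hu, §4.12] gives maps $\Delta(w_{ij}\kappa)\to\Delta(\kappa)$ that depend polynomially on $\kappa\in Y_I$ and are injective for every $\kappa$. Let $\mathbf X_I$ be the cokernel. It is flat, since the weight spaces of the universal Verma modules are finite free over $\mathcal O(Y_I)$.

Let $M_I$ be the completed stalk of $\mathcal M_{\mathbf X_I}$ at $x_k$.

**Proposition 5.1.** *In both cases, for $i\in I$, the operator*
$$(\nu-s_i)\prod_{l\notin I}(\nu-s_l)$$
*is zero on $\mathcal V\otimes_{A_k}M_I$.*

Case (a) is a density argument of the kind used by Berger–Colmez, Ding and Wu (see [Wu1]). In case (b), dominant weights need not be dense in $Y_I$, and we use companion points instead.

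*Proof.* Choose a standard neighbourhood $\mathrm{Sp}\,A$ of $x_k$ carrying $\rho_A$. By Lemma 3.2, we may assume that $P=\mathcal M_{\mathbf X_I}(\mathrm{Sp}\,A)$ is projective over $\mathcal O(\Omega\cap Y_I)$. For $r\geq1$ put
$$\Theta_r=\prod_f(\nabla-f),$$
where $f$ runs over the *distinct functions on $Y_I$* among the $\kappa_l+a$, with $1\le l\le n$ and $0\le a<r$. We claim that
$$\Theta_r=0\quad\text{on }(\mathcal D^+/t^r)\otimes_AP.\tag{2}$$

This module is finite projective over $\mathcal O(\Omega\cap Y_I)$. So it suffices to check (2) on the fibres at a Zariski dense set of integral weights $k'$. The fibre of $P$ at $k'$ is the sum of the modules $Z=\Phi_y((\mathbf X_I)_{k'})$, over the points $y\in\mathrm{Sp}\,A$ above $k'$. We must show that $\Theta_r$, specialized at $k'$, kills $\mathcal D^+(\rho_Z)/t^r$ whenever $Z\ne0$.

*Case (a).* Take $k'\in\Omega\cap Y_I$ integral and strictly decreasing at every embedding, with all consecutive gaps greater than $C_A$ except those inside $I$. These weights are Zariski dense.

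The kernel of $(\mathbf X_I)_{k'}\to L(k')$ is the sum of the images of the $\Delta(wk')$, for the simple reflections $w$ outside the block $I$. By Lemma 3.3, $Z=\Phi_y(L(k'))$, which is dual to a space of locally algebraic vectors. By (A4), $\mathbb T$ acts on $Z$ by scalars, so $\rho_Z\cong\rho_y\otimes C_Z$, and $\rho_y$ is de Rham. Hence $\nabla$ is semisimple on $\mathcal D^+(\rho_Z)/t^r$, with eigenvalues among the $k'_l+a$. This proves (2) in case (a), at every integral point with absolutely irreducible Galois representation.

*Case (b).* Take $k'\in\Omega\cap Y_I$ integral such that, after deleting the entry $(\tau,i)$, it is decreasing at every embedding with all gaps greater than $C_A+h$. These weights are again Zariski dense. We have $k'_i=k'_j+h$, and any other two entries at one embedding differ by more than $C_A$.

By (A7) and Lemma 3.3, $\Phi_y$ kills every constituent of $\Delta(k')$ except possibly $L(k')$ and $L(w_{ij}k')$. The latter has multiplicity one and occurs in $\Delta(w_{ij}k')$. Therefore $Z=\Phi_y(L(k'))$.

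Let $k''$ be the decreasing rearrangement of $k'$. Then $k''_{j-1}=k'_i$ and $k''_j=k'_j$. The module $L(k')$ occurs in $\Delta(k'')$. It does not occur in $\Delta(w_{j-1,j}k'')$: the sum of the first $j-1$ entries at $\tau$ is larger for $k'$ than for $w_{j-1,j}k''$, and the swaps defining $\uparrow$ never increase this sum. Thus $Z$ is a subquotient of
$$\Phi_y\big(\Delta(k'')/\Delta(w_{j-1,j}k'')\big).$$

This is the fibre, at the companion point $y_{k''}$, of the family of type (a) for $\{j-1,j\}$. The operator $\Theta_r$ of that family at $k''$ is the same polynomial in $\nabla$ as our $\Theta_r$ at $k'$. Case (a), together with the independence of $\rho_Z$ from the chosen companion, proves (2).

*Conclusion.* Choose integers $e\ge\max_l k_l$ and $r>e-\min_l k_l$. Over any Artinian quotient of $A_k$, the generalized $e$-eigenspace of $\nabla$ on $\mathcal D^+/t^r$ is $t^e\mathcal V$, with $\nabla=e+\nu$. On it, the factor $\nabla-\kappa_l-a$ is invertible unless $k_l+a=e$, in which case it equals $\nu-s_l$. The factors of this last kind with $l\in I$ coincide, and are counted once in $\Theta_r$. So (2) gives the proposition modulo every power of the maximal ideal. ∎

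**Corollary 5.2.** *In case (a) with $I=\{1,\dots,m\}$, if $x$ is regular at $v$, then $\nu=s_1$ on $\mathcal F_m\otimes M_I$.*

*Proof.* For $l>m$, the operator $\nu-s_l$ on $\mathcal F_m\otimes M_I$ is triangular with diagonal entries $s_1-s_l$. It is injective because $M_I$ is free over $\widehat{\mathcal O}_{Y_I,k}$. Cancel these factors in Proposition 5.1. ∎

## 6. Companion points

**Proposition 6.1.** *Suppose $x$ is regular at $v$ and $x_k\in\mathcal E$. Suppose that $\Phi(\Delta(w_{ij}k))=0$ whenever $i<j$ and $k_i>k_j$. Then $k_\tau=k^0_\tau$.*

*Proof.* Let $\mathcal O$ be the normalization of the quotient of $A_k$ by a minimal prime. It is a normal local domain, finite over $\Lambda$ and containing $\Lambda$.

Let $i<j$ with $k_i>k_j$, and put $I=\{i,j\}$. By Lemma 3.2 and the hypothesis, $M_k/(s_i-s_j)M_k\to M_I$ is a surjection of free $\Lambda/(s_i-s_j)$-modules of equal rank. So it is an isomorphism.

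By Proposition 5.1, every matrix entry $b\in A_k$ of $\prod_{l\ne j}(\nu-s_l)$ therefore satisfies $bM_k\subset(s_i-s_j)M_k$. Then $b/(s_i-s_j)$ preserves $M_k$, so it is integral over $\Lambda$. Thus
$$\frac1{s_i-s_j}\prod_{l\neq j}(\nu-s_l)\in\mathrm{End}(\mathcal V\otimes\mathcal O)\qquad\text{if }i<j\text{ and }k_i>k_j.\tag{3}$$

Choose a basis $e_1,\dots,e_n$ of $\mathcal V$ adapted to $\mathcal F_\bullet$. Over $\mathrm{Frac}\,\mathcal O$, let $u_j\in e_j+\mathcal F_{j-1}$ be the eigenvector of $\nu$ with eigenvalue $s_j$. Then
$$u_j=\prod_{l<j}\frac{\nu-s_l}{s_j-s_l}\,e_j=\prod_{l\ne j}\frac{\nu-s_l}{s_j-s_l}\,e_j.\tag{4}$$
Fix $a\in\mathbf Z$, and put $S=\{l:k_l\le a\}$ and $\omega=\bigwedge_{l\in S}u_l$. We claim that $\omega$ has coordinates in $\mathcal O$.

By normality, it suffices to check this at each height one prime $\mathfrak q$. The prime $\mathfrak q\cap\Lambda$ has height one, so it contains at most one of the differences $s_i-s_j$ with $i<j$. If it contains none, all the $u_l$ are integral at $\mathfrak q$.

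Suppose it contains $s_i-s_j$. The first formula in (4) shows that $u_l$ is integral at $\mathfrak q$ for $l\ne j$, so we may assume $j\in S$. There are two cases.

* If $i\notin S$, then $k_i>k_j$. So $u_j$ is integral at $\mathfrak q$, by (3) and the second formula in (4).
* If $i\in S$, omit the factor $l=i$ from the first formula in (4). The resulting vector is integral at $\mathfrak q$, and differs from $u_j$ by a multiple of $u_i$. So $u_i\wedge u_j$ is integral at $\mathfrak q$.

This proves the claim.

Now $\omega$ equals $\bigwedge_{l\in S}e_l$ plus terms with smaller sum of indices, and it spans $\det H_a$ generically. Being integral with one coordinate equal to $1$, it generates $\det(H_a\otimes\mathcal O)$.

Reduce modulo the maximal ideal. The leading Plücker coordinate of $H_a$ is indexed by $S$. So $S$ is the set of $l$ for which $H_a\cap\mathcal F_l\not\subset\mathcal F_{l-1}$ in the closed fibre. By Lemma 4.1(3),
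$$\{l:k_l\le a\}=\{l:k^0_l\le a\}.$$
This holds for all $a$, so $k_\tau=k_\tau^0$. ∎

**Proof of Theorem B.** Suppose $x_k\in\mathcal E$. Choose $k'\uparrow k$ minimal with $\Phi(\Delta(k'))\ne0$. Proposition 6.1, applied at every $\tau$, gives $k'=k^0$. So $k^0\uparrow k$. Taking $k=\kappa(x)$ also shows that $x_{k^0}\in\mathcal E$.

Conversely, if $k^0\uparrow k$, then $0\ne\Phi(\Delta(k^0))\subset\Phi(\Delta(k))$ by exactness. ∎

## 7. Classicality

**Proposition 7.1.** *Suppose that $x$ is regular at $v$, and that $\rho_x$ is $\tau$-de Rham with distinct $\tau$-weights. Let $k_\tau^+$ be these weights in decreasing order. Let $X'$ be an integral highest weight module for $\prod_{\sigma\ne\tau}\mathfrak{gl}_n$, and put $\Psi(X)=\Phi(X\otimes X')$. If $\Psi(\Delta(k^0_\tau))\ne0$, then $\Psi(L(k_\tau^+))\ne0$.*

*Proof.* We display only the $\tau$-component of a weight; the other components are those of $X'$. If $k_1>\dots>k_m$, let $\Delta^m(k)$ be the parabolic Verma module for the Levi subalgebra $\mathfrak{gl}_m\times\mathfrak{gl}_1^{n-m}$. Let $k^{(m)}$ be $k_\tau^0$ with its first $m$ entries put in decreasing order.

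We show by induction on $m$ that $\Psi(\Delta^m(k^{(m)}))\ne0$. The case $m=1$ is the hypothesis, and the case $m=n$ is the conclusion. Assume that the assertion holds for some $m<n$ and fails for $m+1$.

*Step 1: a surjection.* Let $b_0<\dots<b_m$ be the first $m+1$ entries of $k^0_\tau$, reordered. For $0\le i\le m$ put
$$k[i]=(b_m,\dots,\widehat{b_i},\dots,b_0,\ b_i,\ k^0_{m+2},\dots,k^0_n),\qquad\Delta_i=\Delta^m(k[i]).$$
Take the parabolic BGG resolution [Le] for $\mathfrak{gl}_m\times\mathfrak{gl}_1\subset\mathfrak{gl}_{m+1}$, and induce it to $\mathfrak{gl}_n$. This gives an exact sequence
$$0\to\Delta_m\to\dots\to\Delta_0\to\Delta^{m+1}(k^{(m+1)})\to0 .$$

The weight $k^{(m)}$ is one of the $k[i]$. So there is a least $i$ with $Z=\Psi(\Delta_i)\ne0$. By assumption, $\Psi$ kills the last term of the sequence. Hence $i<m$, and
$$\Psi(\Delta_{i+1})\longrightarrow Z\quad\text{is surjective}.$$
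In particular, $C_Z$ is a quotient of both $A_{k[i]}$ and $A_{k[i+1]}$.

*Step 2: the Hodge flag on $\mathcal F_{m+1}$.* Let $j\in\{i,i+1\}$. Work over $A_{k[j]}$, and put $\mathcal W=\mathcal F_{m+1}$.

At every generic point, the kernel of $\mathcal W\to\mathcal V/H_{b_l}$ has dimension $l+1$, by the description at the end of §4. At the closed point it also has dimension $l+1$, by Lemma 4.1(3). This is where we use that the $b_l$ are the first $m+1$ entries of $k^0_\tau$.

Since $A_{k[j]}$ is reduced and local, the cokernel of this map is free. Therefore the modules
$$\mathcal W_l=\mathcal W\cap H_{b_l}\qquad(0\le l\le m)$$
form a full flag of direct summands of $\mathcal W$, and their formation commutes with base change. Put $\mathcal W_{-1}=0$.

In $k[j]$, the entry $b_j$ is in position $m+1$. Checking at the generic points gives
$$\mathcal W_{j-1}\subset\mathcal F_m,\qquad\nu=s_{m+1}\ \text{ on }\ \mathcal W_j/\mathcal W_{j-1}\qquad\text{over }A_{k[j]}.\tag{5}$$

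*Step 3: factoring the weight variable.* Work over $A_{k[i]}$, and write $s=s_{m+1}$. Deform $\Delta_i\otimes X'$ by varying only the entry $(\tau,m+1)$. This is a family over a line. Let $M$ be the completed stalk of its sheaf at $x_{k[i]}$.

By Lemma 3.2, $M$ is finite free over $E[[s]]$ and $M/sM=Z$. It is a quotient of $M_{\{1,\dots,m\}}$ on which $s_1=0$. By Corollary 5.2, $\nu$ kills $\mathcal F_m\otimes M$.

Choose $f\in\mathcal W$ generating $\mathcal W/\mathcal F_m$, and $e\in\mathcal W_i$ generating $\mathcal W_i/\mathcal W_{i-1}$. Choose a linear form $\lambda$ on $\mathcal W$ with $\lambda(e)=1$ and $\lambda(\mathcal W_{i-1})=0$. Define $c,d\in A_{k[i]}$ by
$$e=cf+e'\quad(e'\in\mathcal F_m),\qquad d=\lambda(\nu f).$$
By (5), $s=\lambda(\nu e)=cd+\lambda(\nu e')$. The last term kills $M$. Hence
$$s=cd\quad\text{on }M.\tag{6}$$
Since $\rho_x$ is $\tau$-de Rham, $d$ lies in the maximal ideal of $A_{k[i]}$.

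*Step 4: the contradiction.* Over the common quotient $C_Z$, the Galois representations coming from $A_{k[i]}$ and $A_{k[i+1]}$ are isomorphic. Under this isomorphism the filtrations $H_\bullet$ agree, and the flags $\mathcal F_\bullet$ agree by Lemma 4.1(2). By the base change property in Step 2, the flags $\mathcal W_\bullet$ agree too.

Now (5) for $j=i+1$ gives $\mathcal W_i\subset\mathcal F_m$ over $C_Z$. So $c$ maps to $0$ in $C_Z$, and therefore kills $Z=M/sM$. With (6), this gives
$$cM\subset sM=cdM .$$
By (6), $c$ is injective on $M$. So $M=dM$, and Nakayama's lemma gives $M=0$. This contradicts $Z\neq0$. ∎

**Proof of Theorem C.** Suppose $\rho_x$ is $\tau$-de Rham for all $\tau\in J$. Among the weights $k\uparrow\kappa(x)$ that agree with $\kappa(x)$ outside $J$ and satisfy $\Phi(\Delta(k))\ne0$, choose a minimal one. By Proposition 6.1, $k_\tau=k^0_\tau$ for all $\tau\in J$.

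Apply Proposition 7.1 to the embeddings in $J$ one after another. Each application replaces a factor $\Delta(k^0_\tau)$ by $L(k_\tau^+)$ and keeps $\Phi$ nonzero. By (1), $x_{k^J}$ is $J$-classical.

Conversely, suppose $x_{k^J}$ is $J$-classical, and let $\tau\in J$. Take $I=\{1,\dots,n\}$ in case (a) of §5. Then $M_I\ne0$, and Proposition 5.1 says that every matrix entry of $\nu-s_1$ kills $M_I$. These entries therefore lie in the maximal ideal. So $\nu$ vanishes at the closed point, and $\rho_x$ is $\tau$-de Rham. ∎

**Proof of Theorem A.** The Sen weights of a de Rham representation are integers, so $x$ is integral. Apply Theorem C with $J=\Sigma$. ∎

## References

* [BC] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).
* [BD] C. Breuil, Y. Ding, *Bernstein eigenvarieties*, arXiv:2109.06696.
* [BHS1] C. Breuil, E. Hellmann, B. Schraen, *Une interprétation modulaire de la variété trianguline*, Math. Ann. 367 (2017).
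* [BHS2] C. Breuil, E. Hellmann, B. Schraen, *Smoothness and classicality on eigenvarieties*, Invent. Math. 209 (2017).
* [BHS3] C. Breuil, E. Hellmann, B. Schraen, *A local model for the trianguline variety and applications*, Publ. Math. IHÉS 130 (2019); arXiv:1702.02192.
* [BPS] S. Bijakowski, V. Pilloni, B. Stroh, *Classicité de formes modulaires surconvergentes*, Ann. of Math. 183 (2016).
* [Br] C. Breuil, *Vers le socle localement analytique pour $\mathrm{GL}_n$ II*, Math. Ann. 361 (2015).
* [Ch1] G. Chenevier, *Familles $p$-adiques de formes automorphes pour $\mathrm{GL}_n$*, J. reine angew. Math. 570 (2004).
* [Ch2] G. Chenevier, *Une correspondance de Jacquet–Langlands $p$-adique*, Duke Math. J. 126 (2005).
* [Ch3] G. Chenevier, *On the infinite fern of Galois representations of unitary type*, Ann. Sci. ÉNS 44 (2011).
* [CH] G. Chenevier, M. Harris, *Construction of automorphic Galois representations, II*, Camb. J. Math. 1 (2013).
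* [Col] R. Coleman, *Classical and overconvergent modular forms*, Invent. Math. 124 (1996).
* [Di] Y. Ding, *On some partially de Rham Galois representations*, arXiv:1410.4597.
* [Em1] M. Emerton, *Jacquet modules of locally analytic representations of $p$-adic reductive groups I*, Ann. Sci. ÉNS 39 (2006).
* [Em2] M. Emerton, *On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms*, Invent. Math. 164 (2006).
* [Fo] J.-M. Fontaine, *Arithmétique des représentations galoisiennes $p$-adiques*, Astérisque 295 (2004).
* [Gu] L. Guerberoff, *Modularity lifting theorems for Galois representations of unitary type*, Compos. Math. 147 (2011).
* [Ha] D. Hansen, *Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality*, J. reine angew. Math. 730 (2017).
* [He] Y. He, *Companion points and locally analytic socle conjecture for Steinberg case*, arXiv:2401.13242.
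* [HHS] E. Hellmann, V. Hernandez, B. Schraen, *Patching and multiplicities of $p$-adic eigenforms*, arXiv:2406.01129.
* [Hs] C.-Y. Hsu, *Partial classicality of Hilbert modular forms*, arXiv:2109.00470.
* [Hu] J. Humphreys, *Representations of semisimple Lie algebras in the BGG category $\mathcal O$*, AMS, 2008.
* [J1] Y. Jiang, *Classicality for Hilbert modular forms*, arXiv:2605.18426.
* [J2] Y. Jiang, *Fontaine operators and Vinberg semigroups*, arXiv:2611.35340.
* [Ki] M. Kisin, *Overconvergent modular forms and the Fontaine–Mazur conjecture*, Invent. Math. 153 (2003).
* [KPX] K. Kedlaya, J. Pottharst, L. Xiao, *Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules*, J. Amer. Math. Soc. 27 (2014).
* [Le] J. Lepowsky, *A generalization of the Bernstein–Gelfand–Gelfand resolution*, J. Algebra 49 (1977).
* [Liu] R. Liu, *Cohomology and duality for $(\varphi,\Gamma)$-modules over the Robba ring*, IMRN (2008).
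* [Lo] D. Loeffler, *Overconvergent algebraic automorphic forms*, Proc. London Math. Soc. 102 (2011).
* [Pan] L. Pan, *On locally analytic vectors of the completed cohomology of modular curves II*, arXiv:2209.06366.
* [Ti] Y. Tian, *Classicality of overconvergent Hilbert eigenforms: case of quadratic residue degrees*, arXiv preprint (2011).
* [Wu1] Z. Wu, *Local models for the trianguline variety and partially classical families*, arXiv:2103.03823.
* [Wu2] Z. Wu, *Companion points on the eigenvariety with non-regular weights*, arXiv:2108.13879.
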